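\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}

\def\om{\omega}
\def\kk{\kappa}
\def\restr{\mathbin{\upharpoonright}}
\def\cat{{}^\frown}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Normal Moore spaces when $2^{\aleph_0}<\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 54E30, 03E05; Secondary 54D15, 54A35, 03E50}
\keywords{normal Moore space conjecture, collectionwise normality, prediction principles}

\begin{abstract}
We show that $2^{\aleph_0}<\aleph_\omega$ implies the existence of a normal Moore space which is not metrizable.
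In particular, the normal Moore space conjecture is incompatible with $2^{\aleph_0}=\aleph_2$, which answers a question of Tall.
The construction rests on a variant of the $\bar\lambda$-Black Box, for which complete proofs are given.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A regular $T_1$-space is called a \emph{Moore space} if it has a \emph{development}, that is, a sequence of open covers
whose stars at any given point form a neighbourhood base at that point. Metrizable spaces are normal Moore spaces, and the converse
statement, which goes back to Jones \cite{Jo}, is known as the \emph{normal Moore space conjecture}. Bing \cite{Bi} proved that a Moore space is
metrizable exactly when it is \emph{collectionwise normal}, meaning that the members of any discrete family of closed sets have pairwise disjoint
neighbourhoods. Whether normality alone suffices depends on the underlying set theory. Martin's Axiom with
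$2^{\aleph_0}>\aleph_1$ yields a separable counterexample \cite{Ta77}. On the other hand, Nyikos \cite{Ny} derived the conjecture from the
Product Measure Extension Axiom, which is consistent relative to a strongly compact cardinal, and Dow, Tall and Weiss \cite{DTW}
obtained it by adding supercompact many Cohen reals. We refer to \cite{Fl84} for a survey of the classical results.

In these models of the conjecture the continuum is at least as large as the first weakly inaccessible cardinal.
That it cannot take its smallest value is a theorem of Fleissner \cite{Fl82a,Fl82b}.

\begin{theorem}\label{mainF}
If $2^{\aleph_0}=\aleph_1$, then there is a normal Moore space which is not metrizable.
\end{theorem}

Fleissner also carried out his construction at successors of suitable singular cardinals, and concluded that the conjecture
requires an inner model with a measurable cardinal. Tall \cite{Ta90} asked whether the conjecture is consistent with $2^{\aleph_0}=\aleph_2$.
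The counterexamples just mentioned cover this value of the continuum only under additional hypotheses, and as far as we know,
no value other than $\aleph_1$ has been shown to refute the conjecture by itself. We answer Tall's question in the negative, and
do the same for every $\aleph_k$.

\begin{theorem}[ZFC]\label{main}
Suppose that $2^{\aleph_0}\le\aleph_k$ for an integer $k\ge 1$. Then there is a normal metacompact Moore space of weight $\aleph_k$
which is not collectionwise normal, and hence not metrizable.
\end{theorem}

Our method comes from abelian group theory. The $\bar\lambda$-Black Box of Shelah \cite{Sh}, see also \cite{GS}, places one simple
prediction principle on each of $k$ increasing cardinals. Dugas, Herden and Shelah \cite{DHS} use it to build an extension of an
$\aleph_k$-free group which does not split: the prediction defeats every candidate for a splitting map, although all small
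configurations are free. We will use the same arrangement, with one ladder system on each of $\aleph_1,\ldots,\aleph_k$.
Here the prediction defeats every attempt to separate a certain discrete family, while the freeness of small configurations
leads to normality.

The topological side of the construction follows Navy \cite{Na} and Fleissner \cite{Fl82b}. From them we take the
shape of the space, a Baire space together with isolated points indexed by interlacing pairs of finite sequences. It is Fleissner's idea
to let these sequences guess traces of the set to be separated, and to use ladders and the gaps of a club when the guess fails.
For $k=1$ our argument is a variant of his. The difficulty for $k>1$ is that a guess can fail at any of $k$ levels, and that two
interlacing sequences need not fail for the same reason. Lemmas~\ref{propagate} and~\ref{exit} are designed to overcome this.

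Section \ref{2} reduces Theorem \ref{main} to two combinatorial conditions. The Black Box is set up in Section \ref{3},
the two conditions are verified in Section \ref{4}, and Section~\ref{5} comments on the role of $\aleph_\om$.
Since $2^{\aleph_0}\ne\aleph_\om$ by K\"onig's theorem, we can record the following consequence.

\begin{corollary}
If every normal Moore space is metrizable, then $2^{\aleph_0}>\aleph_\om$.
\end{corollary}

\section{A criterion for normal nonmetrizable Moore spaces}\label{2}

Let $D$ and $\cA$ be nonempty sets. For $t<\om$ put $\Sigma_t=D\times\cA^t$, and let $\Sigma=\bigcup_{t<\om}\Sigma_t$.
An element $\sigma=(d,a_1,\ldots,a_t)$ of $\Sigma_t$ is a \emph{node} of \emph{length} $t$ with \emph{root} $d$.
We write $\sigma\restr m=(d,a_1,\ldots,a_m)$ for $m\le t$, and $\sigma\cat a=(d,a_1,\ldots,a_t,a)$.
Let $Y$ be the set of all infinite sequences $(d,a_1,a_2,\ldots)$, and let $Y_\sigma$ consist of those which extend $\sigma$.
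A set $\cB\subseteq\Sigma$ is a \emph{bar} if $Y=\bigcup_{\sigma\in\cB}Y_\sigma$.

Suppose that for each $n<\om$ we are given a set $\cE_n\subseteq\Sigma_n\times\Sigma_n$ of pairs of nodes with distinct roots.
We call these pairs \emph{edges} of length $n$, and their two entries \emph{ends}. Put $X=Y\cup\bigcup_{n<\om}\cE_n$ and
\[ O(\sigma)=Y_\sigma\cup\{\text{edges with an end that extends or equals }\sigma\}.\]
We topologize $X$ by declaring edges to be isolated and taking the sets $O(x\restr t)$ $(t<\om)$ as a neighbourhood base at $x\in Y$.
Spaces of this kind go back to \cite{Na,Fl82b}.

\begin{theorem}\label{crit}
Assume the following two conditions.
\begin{itemize}
\item[(i)] For every $l<\om$ and $W\subseteq\Sigma_l$ there are $t\ge l$ and $h:\Sigma_t\to\om$ such that
\[\sigma\restr l\in W\iff\sigma'\restr l\in W\]
whenever $(\sigma,\sigma')\in\cE_n$ and $n\ge\max\{t,h(\sigma\restr t),h(\sigma'\restr t)\}$.
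\item[(ii)] For every bar $\cB$ there is an edge with both ends in $\cB$.
\end{itemize}
Then $X$ is a normal metacompact Moore space which is not collectionwise normal.
\end{theorem}

\begin{proof}
An edge of length $n$ lies in no $O(\sigma)$ with $\sigma$ longer than $n$. Hence $X$ is a $T_1$-space, and the covers
consisting of all $O(\sigma)$ with $\sigma\in\Sigma_t$ and all singletons of edges form a development.
Given an open cover of $X$, consider the nodes $\sigma$ which are minimal such that $O(\sigma)$ lies in a member of the cover.
These sets $O(\sigma)$ and the singletons of edges form an open refinement in which each point lies in at most three sets. So $X$ is metacompact.

For normality, let $W\subseteq\Sigma_l$, and take $t$ and $h$ from (i). Let $U$ be the union of all $O(\tau)$ such that
$\tau\restr l\in W$ and $\tau$ has length at least $t$ and at least $h(\tau\restr t)$. Define $V$ in the same way from $\Sigma_l\setminus W$.
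A point of $U\cap V$ would be an edge violating (i). Thus
\begin{equation}\label{sepW}
\bigcup_{\sigma\in W}Y_\sigma\ \text{ and }\bigcup_{\sigma\in\Sigma_l\setminus W}Y_\sigma\ \text{ have disjoint neighbourhoods.}
\end{equation}
Now let $H,K\subseteq Y$ be disjoint and closed. Applying \eqref{sepW} to $\{\sigma\in\Sigma_l\mid Y_\sigma\cap K=\emptyset\}$ for each $l$,
we obtain open sets $U_l$ which cover $H$ and whose closures miss $K$. Likewise there are open sets $V_l$ which cover $K$ and whose closures miss $H$. Then
\[\bigcup_{l<\om}\Big(U_l\setminus\bigcup_{m\le l}\overline{V_m}\Big)\quad\text{and}\quad
\bigcup_{l<\om}\Big(V_l\setminus\bigcup_{m\le l}\overline{U_m}\Big)\]
separate $H$ and $K$. If $H,K\subseteq X$ are arbitrary disjoint closed sets, and the open sets $U,V$ separate $H\cap Y$ and $K\cap Y$, then
$(U\setminus K)\cup H$ and $(V\setminus H)\cup K$ are disjoint open sets separating $H$ and $K$. So $X$ is normal, and in particular regular.

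Finally, $\{Y_d\mid d\in D\}$ is a discrete family of closed sets. Let $U_d\supseteq Y_d$ be open. The nodes $\sigma$ with $O(\sigma)\subseteq U_d$,
where $d$ is the root of $\sigma$, form a bar. The edge provided by (ii) lies in $U_d\cap U_{d'}$ for two distinct roots $d,d'$.
\end{proof}

\section{The Black Box}\label{3}

Nothing in this section depends on cardinal arithmetic. We use standard facts on clubs and stationary sets, including Fodor's lemma, as in \cite{Je}.
Readers interested mainly in the topological application need only Notation \ref{nota}, Lemma \ref{press}, Definitions \ref{linkdef} and \ref{boxdef},
Lemma \ref{propagate} and Theorem \ref{bb}.

\subsection{Ladders and countable sets}\label{3.1}

\begin{notation}\label{nota}
Let $\kk<\aleph_\om$ be an infinite cardinal.
\begin{enumerate}
\item[(a)] For each $\beta$ with $\kk\le\beta<\kk^+$ fix a surjection $e_\beta$ from $\kk$ onto the interval $[\kk,\beta]$ with $e_\beta(0)=\beta$.
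For $\alpha\in[\kk,\beta]$ let $c(\alpha,\beta)=c(\beta,\alpha)$ be the least $\nu<\kk$ with $e_\beta(\nu)=\alpha$.
\item[(b)] Let $E_{\kk^+}=\{\delta\mid\kk<\delta<\kk^+,\ \cf\delta=\om\}$. For each $\delta\in E_{\kk^+}$ fix a strictly increasing cofinal
map $\eta_\delta:\om\to[\kk,\delta)$, the \emph{ladder} of $\delta$.
\item[(c)] A set $N\subseteq\aleph_\om$ is \emph{$e$-closed} if $0\in N$ and $e_\beta(\nu)\in N$ for all $\beta,\nu\in N$ for which $e_\beta(\nu)$ is defined.
\item[(d)] For $a:\om\to\kk$ put $[a]=\ran a$ and $[a]_n=\{a(0),\ldots,a(n)\}$. Let $\cA_\kk$ be the set of all such $a$ with $[a]$ $e$-closed.
A set $G\subseteq\cA_\kk$ is \emph{cofinal} if every countable subset of $\kk$ is contained in $[a]$ for some $a\in G$.
\item[(e)] A \emph{set mapping} on $\kk$ is a function $F$ from $\kk$ to the countable subsets of $\kk$. We write
$F\langle N\rangle=\bigcup_{\alpha\in N}F(\alpha)$.
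\end{enumerate}
\end{notation}

The next two lemmas are elementary and essentially well known. The first is in the spirit of Kuratowski's characterization of the alephs \cite{Ku}.

\begin{lemma}\label{basic}
Let $\kk<\aleph_\om$ be an infinite cardinal.
\begin{itemize}
\item[(i)] For $\kk\le u<\kk^+$ there is $b_u:[\kk,u]\to\kk$ with $c(\alpha,\beta)\le\max\{b_u(\alpha),b_u(\beta)\}$ for all distinct $\alpha,\beta\in[\kk,u]$.
\item[(ii)] Let $S\subseteq\kk^+$ be unbounded, let $\phi(\delta)$ be a set of size $<\kk$ for each $\delta\in S$, and let $r<\om$. Then there are
$\delta_0<\ldots<\delta_r$ in $S$ with $\delta_i\notin\phi(\delta_j)$ for $i<j$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The map $c(\cdot,u)$ is injective on $[\kk,u]$ and $\kk$ is regular. So we may put
$b_u(\alpha)=\sup\{c(\alpha,\beta)\mid\beta\in[\kk,u],\ c(\beta,u)<c(\alpha,u)\}$.

(ii) Take subsets $S_0,\ldots,S_r$ of $S$ of size $\kk$, each lying entirely below the next, and choose $\delta_i\in S_i$ for $i=r,r-1,\ldots,0$ in this order.
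\end{proof}

\begin{lemma}\label{press}
For $\aleph_1\le\kk<\aleph_\om$ there is $\cS_\kk\subseteq\cA_\kk$ with $|\cS_\kk|\le\kk$ such that the following holds.
For every $f:\cS_\kk\to\om$ there are $n<\om$ and $s\in{}^{n+1}\kk$ for which
\[\{a\in\cS_\kk\mid f(a)=n,\ s\subseteq a\}\]
is cofinal.
\end{lemma}

\begin{proof}
Consider functions $Q$ from the finite sequences in $\kk$ to the countable subsets of $\kk$. A set $N$ is closed under $Q$ if $Q(s)\subseteq N$
for all finite sequences $s$ in $N$. There is a family $\mathcal N_\kk$ of $\kk$ countable subsets of $\kk$ which contains, for every $Q$, a set closed under $Q$.
Indeed, the countable ordinals form such a family for $\aleph_1$. To pass from $\kk$ to $\kk^+$, transport $\mathcal N_\kk$ to each $\beta\in[\kk,\kk^+)$ by a bijection,
and note that every $Q$ on $\kk^+$ has such a $\beta$ as a closure point.

Let $\cS_\kk$ contain one enumeration of each $e$-closed member of $\mathcal N_\kk$. Suppose that the assertion fails for $f$. For every $n$ and $s\in{}^{n+1}\kk$ choose a countable
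set $Q(s)$ witnessing that the displayed set is not cofinal. Enlarge $Q$ so that all sets closed under $Q$ are $e$-closed. Then $[a]$ is closed under $Q$ for some $a\in\cS_\kk$.
This contradicts the choice of $Q(s)$ for $s=a\restr(f(a)+1)$.
\end{proof}

\subsection{The links}\label{3.2}

Let $\aleph_1\le\kk<\aleph_\om$. A \emph{frame} on $\kk$ consists of a set $D$ of size $\kk$, a countable set $M(d)\subseteq\kk$ for each $d\in D$, and
irreflexive relations $\prec_n$ $(n<\om)$ on $D$. We form nodes as in Section \ref{2}, with $\cA=\cA_\kk$. For $\sigma=(d,a_1,\ldots,a_t)$ we write
\[N_0(\sigma)=M(d)\quad\text{and}\quad N_m(\sigma)=[a_m]\quad(1\le m\le t).\]

\begin{definition}\label{linkdef}
A pair of nodes $\sigma=(d,a_1,\ldots,a_t)$, $\sigma'=(d',a'_1,\ldots,a'_t)$ is an \emph{$n$-link} of length $t$ if $d\prec_nd'$ and, for $1\le m\le t$,
\begin{itemize}
\item[(L1)] $N_{m-1}(\sigma')\subseteq N_m(\sigma)\subseteq N_m(\sigma')$,
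\item[(L2)] $[a_m]_n\subseteq N_{m-1}(\sigma')$ and $[a'_m]_n\subseteq N_m(\sigma)$.
\end{itemize}
A statement holds for \emph{almost all links of length $t$} if there is a function $h:\Sigma_t\to\om$, called a \emph{threshold} for it, such that the statement holds for every
$n$-link $(\sigma,\sigma')$ of length $t$ with $n\ge h(\sigma),h(\sigma')$.
\end{definition}

By (L1), the sets of the two nodes alternate in one increasing chain. By (L2), the first $n+1$ entries of each enumeration already occur in the preceding set of this chain.
Restrictions of $n$-links are $n$-links, so a statement which holds for almost all links of some length persists for greater lengths. Finitely many such statements can be combined
by taking the maximum of their thresholds.

\begin{definition}\label{boxdef}
A frame on $\kk$ is a \emph{Black Box} with \emph{delay} $L\ge1$ if it has the following two properties.\medskip

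{\sc prediction:} For all $f:D\to\om$, $g:D\to[\kk]^{<\om}$ and $r:\om\to\om$ there are $n<\om$ and $d_0,\ldots,d_{r(n)}\in D$ such that
$f(d_i)=n$ for all $i$, and
\[d_i\prec_nd_j\quad\text{and}\quad g(d_i)\subseteq M(d_j)\quad\text{for all }i<j.\]

{\sc closure:} For every set mapping $F$ on $\kk$, almost all links $(\sigma,\sigma')$ of length $L$ satisfy $F\langle N_0(\sigma')\rangle\subseteq N_L(\sigma')$.
\end{definition}

Condition (L2) lets the closure property travel along a link.

\begin{lemma}\label{propagate}
Consider a Black Box on $\kk$ with delay $L$. Let $F$ be a set mapping on $\kk$ and $t\ge1$. Then almost all links $(\sigma,\sigma')$ of length $L+t$ satisfy
\[F\langle N_t(\sigma)\rangle\subseteq N_{L+t}(\sigma)\quad\text{and}\quad F\langle N_t(\sigma')\rangle\subseteq N_{L+t}(\sigma').\]
\end{lemma}

\begin{proof}
By the closure property if $t=1$, and by induction otherwise, there is a threshold on $\Sigma_{L+t}$ for the statement
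\begin{equation}\label{ind}
F\langle N_{t-1}(\sigma')\rangle\subseteq N_{L+t-1}(\sigma')\subseteq N_{L+t}(\sigma).
\end{equation}
Increase its value at each node $\tau=(d,a_1,\ldots,a_{L+t})$ so that it bounds the least $q$ with $F(a_t(q))\not\subseteq N_{L+t}(\tau)$, if there is such a $q$.
Whenever $n$ is at least this new value,
\begin{equation}\label{wit}
F\langle[a_t]_n\rangle\subseteq N_{L+t}(\tau)\quad\text{implies}\quad F\langle N_t(\tau)\rangle\subseteq N_{L+t}(\tau).
\end{equation}
Let $(\sigma,\sigma')$ be an $n$-link with $n$ at least the new values at $\sigma$ and $\sigma'$. Since $[a_t]_n\subseteq N_{t-1}(\sigma')$, the first assertion follows from
\eqref{ind} and \eqref{wit}. Since $[a'_t]_n\subseteq N_t(\sigma)$, we then have $F\langle[a'_t]_n\rangle\subseteq N_{L+t}(\sigma)\subseteq N_{L+t}(\sigma')$,
and \eqref{wit} gives the second assertion.
\end{proof}

To put one more ladder system on top of a Black Box, we have to treat infinitely many set mappings with a single threshold. This is possible if
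the set mappings are attached to initial segments of two sequences which agree for a long time.

\begin{lemma}\label{exit}
Consider a Black Box on $\kk$ with delay $L$, and let $t\ge1$. For each finite sequence $s$ in $\kk^+$ let $F_s$ be a set mapping on $\kk$. Then there is
$h:{}^\om(\kk^+)\times\Sigma_{L+t+2}\to\om$ with the following property. If $(\sigma,\sigma')$ is an $n$-link of length $L+t+2$, if
$\eta\restr(n+1)=\eta'\restr(n+1)$, and if $n\ge h(\eta,\sigma),h(\eta',\sigma')$, then for all $q<\om$,
\[F_{\eta\restr q}\langle N_t(\sigma)\rangle\subseteq N_{L+t+2}(\sigma)\quad\text{and}\quad
F_{\eta'\restr q}\langle N_t(\sigma')\rangle\subseteq N_{L+t+2}(\sigma').\]
\end{lemma}

\begin{proof}
Let $h_s$ be a threshold from Lemma \ref{propagate} for $F_s$ and $t+1$, viewed as a function on $\Sigma_{L+t+2}$. Given $(\eta,\sigma)$, let
\begin{align*}
q_1(\eta,\sigma)&=\min\{q\mid F_{\eta\restr q}\langle N_{t+1}(\sigma)\rangle\not\subseteq N_{L+t+1}(\sigma)\},\\
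q_2(\eta,\sigma)&=\min\{q\mid F_{\eta\restr q}\langle N_{t}(\sigma)\rangle\not\subseteq N_{L+t+2}(\sigma)\},
\end{align*}
whenever these exist. Let $J$ be the largest of those which exist, with $J=0$ if neither does. Define $h(\eta,\sigma)$ as the maximum of $J$ and
the numbers $h_{\eta\restr q}(\sigma)$ for $q\le J$.

Suppose the conclusion fails. Then $q_2$ exists for one of the pairs $(\eta,\sigma)$ and $(\eta',\sigma')$. Denote this pair by $(\theta,\tau)$ and the other one by
$(\theta^*,\tau^*)$. As $q_2(\theta,\tau)\le n$, the sequences $\theta$ and $\theta^*$ have the same initial segment of length $q_2(\theta,\tau)$. In either case (L1) gives
\[N_t(\tau)\subseteq N_{t+1}(\tau^*)\quad\text{and}\quad N_{L+t+1}(\tau^*)\subseteq N_{L+t+2}(\tau).\]
Hence $q=q_1(\theta^*,\tau^*)$ exists, and $q\le q_2(\theta,\tau)$. For $s=\theta\restr q=\theta^*\restr q$ we now have $n\ge h_s(\tau),h_s(\tau^*)$.
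So $F_s\langle N_{t+1}(\tau^*)\rangle\subseteq N_{L+t+1}(\tau^*)$, contrary to the definition of $q$.
\end{proof}

The last lemma of this subsection adapts an argument from \cite{Fl82b}. Its hypothesis (ii) is our counterpart of $\aleph_k$-freeness: a threshold can remove
all links which stay below a given bound.

\begin{lemma}\label{gap}
Let $\kk<\aleph_\om$ be an infinite cardinal. Consider a frame on $\kk^+$ and a map $d\mapsto\delta(d)$ from $D$ to $E_{\kk^+}$ such that
\begin{itemize}
\item[(i)] $d\prec_nd'$ implies $\delta(d)<\delta(d')$ and $\eta_{\delta(d)}\restr(n+1)=\eta_{\delta(d')}\restr(n+1)$,
\item[(ii)] for each $u\in[\kk,\kk^+)$, almost all links $(d,d')$ of length $0$ satisfy $\delta(d')>u$.
\end{itemize}
Then for every set mapping $F$ on $\kk^+$, almost all links $(d,d')$ of length $0$ satisfy $F\langle\delta(d')\rangle\subseteq\delta(d')$.
\end{lemma}

\begin{proof}
Let $C$ be the club of all $\gamma<\kk^+$ with $F\langle\gamma\rangle\subseteq\gamma$, and let $h_u$ be a threshold for (ii). Put $u(\delta)=\min(C\setminus\delta)$.
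For $d\in D$ and $\delta=\delta(d)$ choose $h(d)\ge h_{u(\delta)}(d)$ such that $\eta_\delta(h(d))>\sup(C\cap\delta)$ in case $\delta\notin C$.

Let $d\prec_nd'$ with $n\ge h(d),h(d')$, and write $\delta=\delta(d)$, $\delta'=\delta(d')$. If $\delta'\notin C$, then
\[\delta'>\delta>\eta_\delta(n)=\eta_{\delta'}(n)>\sup(C\cap\delta').\]
So $u(\delta)$ and $u(\delta')$ are the same ordinal $u\ge\delta'$, and $n\ge h_u(d),h_u(d')$. This contradicts the choice of $h_u$.
\end{proof}

\subsection{The prediction}\label{3.3}

We now build Black Boxes one cardinal at a time.

\begin{theorem}[ZFC]\label{bb}
There is a Black Box on $\aleph_k$ for every integer $k\ge1$.
\end{theorem}

For $k=1$, put $D=E_{\aleph_1}$ and $M(\delta)=\delta$. Let $\delta\prec_n\delta'$ if
\[\delta<\delta',\qquad\eta_\delta\restr(n+1)=\eta_{\delta'}\restr(n+1),\qquad c(\delta,\delta')>n.\]
By Lemma \ref{basic}(i), any extension of $b_u$ is a threshold for hypothesis (ii) of Lemma \ref{gap}. That lemma and (L1) give the closure property with delay $1$.
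For the prediction, let $f,g,r$ be given. By Fodor's lemma there are $n$ and a stationary $S\subseteq D$ on which $f$ has the value $n$ and $\eta_\delta\restr(n+1)$ is constant.
Intersecting with a club, we may assume $g(\delta)\subseteq\delta'$ for $\delta<\delta'$ in $S$. It remains to apply Lemma \ref{basic}(ii) to the finite sets
$\phi(\delta')=\{\delta\in S\cap\delta'\mid c(\delta,\delta')\le n\}$.

For the induction step, fix a Black Box $(D,M,\prec_n)$ on $\kk$ with delay $L$. Put $T=L+4$, $E=E_{\kk^+}$ and $\cS=\cS_\kk$. For $\delta\in E$ and $\nu<\kk$ let
\[B(\delta,\nu)=\big\{e_{\eta_\delta(q)}(\mu)\mid q<\om,\ \mu\le\nu\big\},\]
a set of size $<\kk$. We define a frame on $\kk^+$ by
\[\widehat D=E\times(D\times\cS^T),\qquad
\widehat M(\delta,\sigma)=N_T(\sigma)\cup\big\{e_{\eta_\delta(q)}(\mu)\mid q<\om,\ \mu\in N_T(\sigma)\big\},\]
and by letting $(\delta,\sigma)\mathrel{\widehat\prec_n}(\delta',\sigma')$ if
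\begin{itemize}
\item[(a)] $\delta<\delta'$ and $\eta_\delta\restr(n+1)=\eta_{\delta'}\restr(n+1)$,
\item[(b)] $(\sigma,\sigma')$ is an $n$-link of the given Black Box,
\item[(c)] $\ran\eta_\delta\not\subseteq B(\delta',\sup N_{T-1}(\sigma'))$.
\end{itemize}
Note that $|\widehat D|=\kk^+$ and that
\begin{equation}\label{Mhat}
\widehat M(\delta,\sigma)\cap\kk=N_T(\sigma),\qquad\ran\eta_\delta\subseteq\widehat M(\delta,\sigma)\subseteq\delta.
\end{equation}
Theorem \ref{bb} follows once we have checked the two properties of Definition \ref{boxdef} for this frame.

\begin{lemma}
The new frame has the closure property with delay $L+2$.
\end{lemma}

\begin{proof}
We first verify hypothesis (ii) of Lemma \ref{gap}. Let $u\in[\kk,\kk^+)$. Apply Lemma \ref{exit} with $t=1$ to the constant set mappings
\[F_s(\mu)=\{b_u(\beta)\mid\beta\in\ran s\cap[\kk,u]\}.\]
Since $L+3=T-1$, this yields a threshold on $\widehat D$, namely $(\delta,\sigma)\mapsto h(\eta_\delta,\sigma\restr(T-1))$. Suppose that
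$(\delta,\sigma)\mathrel{\widehat\prec_n}(\delta',\sigma')$, that $n$ is at least the threshold at both points, and that $\delta'\le u$. Then $b_u$ maps both $\ran\eta_\delta$ and $\ran\eta_{\delta'}$ into
$N_{T-1}(\sigma')$. Put $\nu=\sup N_{T-1}(\sigma')$. For each $\alpha\in\ran\eta_\delta$ there is $\beta\in\ran\eta_{\delta'}$ above $\alpha$, and Lemma \ref{basic}(i) gives
$c(\alpha,\beta)\le\nu$. Hence $\ran\eta_\delta\subseteq B(\delta',\nu)$, contrary to (c). So Lemma \ref{gap} applies.

Next we relate links of the new frame to links of the old one. For $a\in\cA_{\kk^+}$ let $\bar a$ arise from $a$ by replacing all values $\ge\kk$ with $0$.
Then $\bar a\in\cA_\kk$ and $[\bar a]=[a]\cap\kk$. To a node $\tau=((\delta,\sigma),a_1,\ldots,a_{L+2})$ of the new frame we attach the node
$\bar\tau=\sigma\cat\bar a_1\cat\cdots\cat\bar a_{L+2}$ of the old one. By \eqref{Mhat},
\[N_{T+m}(\bar\tau)=N_m(\tau)\cap\kk\qquad(0\le m\le L+2),\]
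and all these sets contain $0$. Together with (b), this shows that $(\bar\tau,\bar\tau')$ is an $n$-link whenever $(\tau,\tau')$ is.

Now let $F$ be a set mapping on $\kk^+$. For a finite sequence $s$ in $\kk^+$ put
\[\Pi_s=\{\id_\kk\}\cup\{e_\beta\mid\beta\in\ran s,\ \beta\ge\kk\}.\]
For $\mu<\kk$ choose a countable set $F_s(\mu)\subseteq\kk$ such that
\begin{equation}\label{pull}
F(\pi(\mu))\cap\ran\pi'\subseteq\{\pi'(\mu')\mid\mu'\in F_s(\mu)\}\quad\text{for all }\pi,\pi'\in\Pi_s.
\end{equation}
We apply Lemma \ref{gap} to $F$, and Lemma \ref{exit} with $t=T$ to these $F_s$ and the pairs $(\eta_\delta,\bar\tau)$.
We find that almost all links $(\tau,\tau')$ of length $L+2$ satisfy
\begin{equation}\label{both}
F\langle\delta'\rangle\subseteq\delta'\quad\text{and}\quad F_{\eta_{\delta'}\restr q}\langle N_T(\sigma')\rangle\subseteq N_{L+2}(\tau')\ \text{ for all }q<\om,
\end{equation}
where $(\delta',\sigma')$ is the root of $\tau'$.

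Consider such a link, and let $\alpha\in\widehat M(\delta',\sigma')$ and $\gamma\in F(\alpha)$. Then $\gamma<\delta'$. So for a sufficiently long initial segment $s$ of $\eta_{\delta'}$
there are $\pi,\pi'\in\Pi_s$ and $\mu\in N_T(\sigma')$ with $\alpha=\pi(\mu)$ and $\gamma\in\ran\pi'$. By \eqref{pull} and \eqref{both}, $\gamma=\pi'(\mu')$ for some $\mu'\in N_{L+2}(\tau')$.
The set $N_{L+2}(\tau')$ is $e$-closed, and it contains $\ran\eta_{\delta'}$ by \eqref{Mhat} and (L1). Therefore $\gamma\in N_{L+2}(\tau')$.
\end{proof}

\begin{lemma}
The new frame has the prediction property.
\end{lemma}

\begin{proof}
Let $f:\widehat D\to\om$, $g:\widehat D\to[\kk^+]^{<\om}$ and $r:\om\to\om$ be given. We first work with a fixed $\delta\in E$.
Put $f_\delta(\sigma)=f(\delta,\sigma)$ for $\sigma\in D\times\cS^T$. Going down in length, Lemma \ref{press} provides for each $\sigma\in D\times\cS^t$ with $t<T$
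a number $f_\delta(\sigma)$ and a sequence $s(\delta,\sigma)$ of length $f_\delta(\sigma)+1$ such that
\[G(\delta,\sigma)=\{a\in\cS\mid f_\delta(\sigma\cat a)=f_\delta(\sigma),\ s(\delta,\sigma)\subseteq a\}\]
is cofinal. Apply the prediction on $\kk$ to the restriction of $f_\delta$ to $D$, the map $d\mapsto\ran s(\delta,d)$, and $r$. We obtain $n$ and $d_0,\ldots,d_{r(n)}$.

We extend these roots in $T-1$ rounds, in each of which the current nodes receive one new entry in the order $i=0,\ldots,r(n)$. A current node $\sigma$ receives an entry
$a\in G(\delta,\sigma)$ such that $[a]$ contains $N_m(\tau)$ and $\ran s(\delta,\tau)$ for all nodes $\tau$ constructed so far and all $m$ up to the length of $\tau$.
Then $[a]_n=\ran s(\delta,\sigma)$, and the first half of (L2) in the first round holds by the choice of the $d_i$. The order of the choices takes care of all other instances of (L1) and (L2).
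So we arrive at nodes $\sigma_0,\ldots,\sigma_{r(n)}\in D\times\cS^{T-1}$ with $f_\delta(\sigma_i)=n$ such that, writing $s_i=s(\delta,\sigma_i)$,
\begin{equation}\label{conf}
(\sigma_i,\sigma_j)\text{ is an $n$-link and }\ran s_i\subseteq N_{T-1}(\sigma_j)\quad\text{for }i<j.
\end{equation}

Now let $\delta$ vary. There are only $\kk$ possibilities for the finite configuration consisting of $n$, the $\sigma_i$ and the $s_i$. By Fodor's lemma there is a stationary $S\subseteq E$ on which
this configuration and $\eta_\delta\restr(n+1)$ are constant. Intersecting with a club, we may assume that $g(\delta,\sigma)\subseteq\delta'$ for all $\delta<\delta'$ in $S$ and all $\sigma\in D\times\cS^T$.
Let $\nu<\kk$ bound all sets $N_{T-1}(\sigma_i)$, and put
\[\phi(\delta')=\{\delta\in E\mid\ran\eta_\delta\subseteq B(\delta',\nu)\}.\]
Every member of $\phi(\delta')$ is a limit point of $B(\delta',\nu)$, so $|\phi(\delta')|<\kk$. Choose $\delta_0<\ldots<\delta_{r(n)}$ in $S$ by Lemma \ref{basic}(ii).

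In a last round, we choose $a_j\in G(\delta_j,\sigma_j)$ for $j=0,\ldots,r(n)$ and put $\widehat d_j=(\delta_j,\sigma_j\cat a_j)$. We require that $[a_j]$ contain $N_{T-1}(\sigma_i)$ and $\ran s_i$ for all $i$, and that
\[[a_i]\subseteq[a_j]\quad\text{and}\quad g(\widehat d_i)\subseteq\widehat M(\widehat d_j)\quad\text{for }i<j.\]
The last demand can be met because $g(\widehat d_i)\subseteq\delta_j$, and every ordinal in $[\kk,\delta_j)$ is a value of some $e_{\eta_{\delta_j}(q)}$.
Now $f(\widehat d_j)=n$ for all $j$. For $i<j$, conditions (a) and (c) hold by the choice of $\delta_i$ and $\delta_j$, and (b) follows from \eqref{conf} and the last round.
Thus $\widehat d_i\mathrel{\widehat\prec_n}\widehat d_j$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{4}

Let $\kk=\aleph_k\ge2^{\aleph_0}$. Hausdorff's formula gives $\kk^{\aleph_0}=\kk$. By Theorem \ref{bb} we may fix a Black Box on $\kk$, say with delay $L$.
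As before, nodes are formed from $D$ and $\cA=\cA_\kk$. Since $\kk^{\aleph_0}=\kk$, there are an injection $\#:\Sigma\to\kk$ and an enumeration
$\langle A_\alpha\mid\alpha<\kk\rangle$ of all countable subsets of $\kk$.

For $l<\om$ put $l^*=L+l+2$. Let $\sigma=(d,a_1,\ldots,a_n)$ be a node with $l^*\le n$, and let $Z\subseteq\kk$. We say that $\sigma$ \emph{guesses $Z$ at $l$} if
\[Z\cap N_{l+1}(\sigma)=A_\alpha\quad\text{for some }\alpha\in[a_{l^*}]_n.\]
Let $\cE_n$ consist of all pairs $(\sigma,\sigma')\in\Sigma_n\times\Sigma_n$ with the following properties.
\begin{itemize}
\item[(E1)] $(\sigma,\sigma')$ is an $n$-link.
\item[(E2)] $\#(\sigma\restr t)$ and $\#(\sigma'\restr t)$ belong to $N_{t+1}(\sigma)$ for all $t<n$.
\item[(E3)] If $l^*\le n$ and both $\sigma$ and $\sigma'$ guess $Z$ at $l$, then
\[\#(\sigma\restr l)\in Z\iff\#(\sigma'\restr l)\in Z.\]
\end{itemize}
The two ends have distinct roots because $\prec_n$ is irreflexive. Let $X$ be the associated space. It has a base of size $\kk$ and a discrete family of $\kk$ nonempty sets,
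so its weight is $\kk$. It remains to verify the two conditions of Theorem \ref{crit}.

\begin{lemma}
Condition {\rm(i)} of Theorem \ref{crit} holds.
\end{lemma}

\begin{proof}
Given $W\subseteq\Sigma_l$, let $Z=\{\#\tau\mid\tau\in W\}$. Define a set mapping $F$ on $\kk$ as follows. For $\tau\in\Sigma_{l+1}$ let $F(\#\tau)=\{\alpha\}$, where $\alpha$ is
least with $A_\alpha=Z\cap N_{l+1}(\tau)$. All other values of $F$ are empty. Let $h:\Sigma_{l^*}\to\om$ be a threshold from Lemma~\ref{propagate} for $F$ and $t=l+2$.
Increase its value at each $\tau=(d,a_1,\ldots,a_{l^*})$ so that it bounds the least $q$ with $a_{l^*}(q)\in F(\#(\tau\restr(l+1)))$, if there is such a $q$.

Let $(\sigma,\sigma')\in\cE_n$ with $n\ge l^*,h(\sigma\restr l^*),h(\sigma'\restr l^*)$, and let $\rho$ be either of the two ends. By (E2) and (L1), we have $\#(\rho\restr(l+1))\in N_{l+2}(\rho)$.
Lemma \ref{propagate} now shows that the chosen index of $Z\cap N_{l+1}(\rho)$ lies in $N_{l^*}(\rho)$. By the definition of $h$, it occurs at a position $q\le n$ of the enumeration of that set.
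Thus both ends guess $Z$ at $l$, and (E3) gives $\sigma\restr l\in W\iff\sigma'\restr l\in W$.
\end{proof}

\begin{lemma}
Condition {\rm(ii)} of Theorem \ref{crit} holds.
\end{lemma}

\begin{proof}
Let $\cB$ be a bar. We proceed in four steps.\smallskip

\emph{Step 1: Good nodes.} For $n<\om$, call a node of length $n$ \emph{$n$-good} if it belongs to $\cB$. Going down in length, call a node $\sigma$ of length $<n$ \emph{$n$-good} if for some
$s\in{}^{n+1}\kk$ the set
\begin{equation}\label{good}
\{a\in\cA\mid s\subseteq a,\ \sigma\cat a\text{ is $n$-good}\}
\end{equation}
is cofinal. If each $\sigma\cat a$ is $n$-good for some $n$, then Lemma \ref{press} shows that $\sigma$ is $n$-good for some $n$. So a root which is $n$-good for no $n$ could be extended to an
$x\in Y$ with no initial segment in $\cB$. Hence we may choose $f:D\to\om$ such that each root $d$ is $f(d)$-good.

From now on, a node with root $d$ is called \emph{good} if it is $n$-good for $n=f(d)$. For each good $\sigma$ of length $<n$ fix a witness $s_\sigma\in{}^{n+1}\kk$, and let $G_\sigma$ be the
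corresponding set \eqref{good}. As $G_\sigma$ is cofinal, it carries an ultrafilter $\cU_\sigma$ which contains $\{a\in G_\sigma\mid Q\subseteq[a]\}$ for every countable $Q\subseteq\kk$.\smallskip

\emph{Step 2: Limits of guesses.} Fix a root $d$, and let $n=f(d)$. Call $l$ \emph{active} if $l^*\le n$. For active $l$ and $q\le n$ we attach sets $Z^{l,q}_\sigma\subseteq\kk$ to the good nodes $\sigma$ with root $d$
and length at least $l$. If $\sigma=(d,a_1,\ldots,a_n)$, let $Z^{l,q}_\sigma=A_{a_{l^*}(q)}$. For shorter $\sigma$, let
\[Z^{l,q}_\sigma=\{\beta<\kk\mid\beta\in Z^{l,q}_{\sigma\cat a}\text{ for $\cU_\sigma$-almost all }a\}.\]
We also attach finite functions $p^l_\sigma$ to the good nodes with root $d$ and length at most $l$. If $\sigma$ has length $l$, then $p^l_\sigma$ has domain $\{Z^{l,q}_\sigma\mid q\le n\}$, and
\[p^l_\sigma(Z)=1\text{ if }\#\sigma\in Z,\qquad p^l_\sigma(Z)=0\text{ otherwise.}\]
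For shorter $\sigma$, let $p^l_\sigma$ consist of the pairs $(Z,\varepsilon)$ which belong to $p^l_{\sigma\cat a}$ for $\cU_\sigma$-almost all $a$. Any finitely many of these pairs lie in a single $p^l_{\sigma\cat a}$,
so $p^l_\sigma$ is again a function with at most $n+1$ elements.

Two functions are \emph{compatible} if their union is a function. Suppose that $\sigma$ is shorter than $l$ and that $p^l_\sigma$ is compatible with a finite $\{0,1\}$-valued function $p$. For $(Z,\varepsilon)\in p$, the pair
$(Z,1-\varepsilon)$ is not in $p^l_\sigma$. Consequently,
\begin{equation}\label{compat}
p^l_{\sigma\cat a}\text{ is compatible with $p$ for $\cU_\sigma$-almost all }a.
\end{equation}

\emph{Step 3: The roots.} Put $g(d)=\ran s_d$ if $f(d)>0$, and $g(d)=\emptyset$ otherwise. Apply the prediction to $f$, $g$ and $r(n)=2^{(n+1)^2}$, obtaining $n$ and $d_0,\ldots,d_{r(n)}$.
For each $i$, the map $(l,Z)\mapsto p^l_{d_i}(Z)$ is a $\{0,1\}$-valued function with at most $(n+1)^2$ elements. Among all $\{0,1\}$-valued functions on the union of the domains of these maps,
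a proportion of at least $1/r(n)$ extends any given one of them. As there are $r(n)+1$ indices, two of the maps have a common extension. We have thus found roots $d\prec_nd'$ with $f(d)=f(d')=n$ such that
$g(d)\subseteq M(d')$, and $p^l_d$ is compatible with $p^l_{d'}$ for all active $l$.\smallskip

\emph{Step 4: The edge.} Starting from $\sigma_0=d$ and $\sigma'_0=d'$, we construct good nodes $\sigma_t=\sigma_{t-1}\cat a_t$ and $\sigma'_t=\sigma'_{t-1}\cat a'_t$ for $1\le t\le n$, choosing
$a_1,a'_1,a_2,a'_2,\ldots$ in this order with $a_t\in G_{\sigma_{t-1}}$ and $a'_t\in G_{\sigma'_{t-1}}$. Once $\sigma_l$ and $\sigma'_l$ are known, we fix a finite set $Q_l\subseteq\kk$ containing $\#\sigma_l$ and $\#\sigma'_l$.
If $l$ is active, we include in $Q_l$ a point of the symmetric difference of $Z^{l,q}_{\sigma_l}$ and $Z^{l,q'}_{\sigma'_l}$ for all $q,q'\le n$ for which these two sets differ. The requirements at stage $t$ are as follows.
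\begin{itemize}
\item[(1)] $[a_t]\supseteq N_{t-1}(\sigma'_{t-1})\cup\ran s_{\sigma'_{t-1}}\cup Q_{t-1}$ and $[a'_t]\supseteq[a_t]$. If $t<n$, then also $[a'_t]\supseteq\ran s_{\sigma_t}$.
\item[(2)] For active $l\ge t$, the function $p^l_{\sigma_t}$ is compatible with $p^l_{\sigma'_{t-1}}$, and $p^l_{\sigma'_t}$ is compatible with $p^l_{\sigma_t}$.
\item[(3)] For active $l<t$ and $q\le n$, the sets $Z^{l,q}_{\sigma_t}$ and $Z^{l,q}_{\sigma_{t-1}}$ agree on $Q_l$, and so do $Z^{l,q}_{\sigma'_t}$ and $Z^{l,q}_{\sigma'_{t-1}}$.
\end{itemize}
Each single choice is subject to finitely many demands, and each demand holds on a set in the relevant ultrafilter. For (1) this is the choice of the ultrafilters, for (2) it is \eqref{compat},
and for (3) it follows from the finiteness of $Q_l$. So the construction goes through.

The nodes $\sigma=\sigma_n$ and $\sigma'=\sigma'_n$ belong to $\cB$. We have $[a_t]_n=\ran s_{\sigma_{t-1}}$ and $[a'_t]_n=\ran s_{\sigma'_{t-1}}$, so (E1) and (E2) follow from (1) and $g(d)\subseteq M(d')$.
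For (E3), let $l$ be active and suppose that both nodes guess $Z$ at $l$, say
\[Z\cap N_{l+1}(\sigma)=Z^{l,q}_\sigma\quad\text{and}\quad Z\cap N_{l+1}(\sigma')=Z^{l,q'}_{\sigma'}.\]
Since $Q_l\subseteq N_{l+1}(\sigma)\subseteq N_{l+1}(\sigma')$, requirement (3) yields
\[Z^{l,q}_{\sigma_l}\cap Q_l=Z\cap Q_l=Z^{l,q'}_{\sigma'_l}\cap Q_l.\]
By the choice of $Q_l$, the sets $Z^{l,q}_{\sigma_l}$ and $Z^{l,q'}_{\sigma'_l}$ are then one and the same set $Z^*$. The functions $p^l_{\sigma_l}$ and $p^l_{\sigma'_l}$ are compatible, by (2) if $l>0$ and by Step 3 if $l=0$.
Hence $\#\sigma_l\in Z^*\iff\#\sigma'_l\in Z^*$. Both ordinals lie in $Q_l$, where $Z^*$ agrees with $Z$. This proves (E3), and $(\sigma,\sigma')$ is the desired edge.
\end{proof}

Theorem \ref{main} now follows from Theorem \ref{crit}.

\section{Final Remark}\label{5}

The assumption $2^{\aleph_0}\le\aleph_k$ entered only through the equation $\kk^{\aleph_0}=\kk$ at the beginning of Section \ref{4}, where nodes and countable sets were coded by ordinals below $\kk$.
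In particular, no restriction is placed on $2^{\aleph_1}$ or on any larger power. Some assumption on the continuum is necessary in view of \cite{Ny,DTW}, provided that the large cardinals used there are consistent.

Our proof of Theorem \ref{bb} has no limit step, and it depends on the small families $\cS_\kk$ of Lemma \ref{press}. It therefore says nothing about values of the continuum above $\aleph_\om$.
We do not know whether the normal Moore space conjecture is compatible with $2^{\aleph_0}=\aleph_{\om+1}$, or whether it implies the existence of a weakly inaccessible cardinal $\le2^{\aleph_0}$.

\end{document}
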